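\documentclass[12pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{1em}{}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}

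\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\Large\textbf{HYPERK\"AHLER DEGENERATIONS WITHOUT KULIKOV MODELS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We show that the Kulikov--Persson--Pinkham theorem does not extend from K3 surfaces to hyperk\"ahler manifolds. A type III degeneration of manifolds of $\Kn$ type determines a primitive isotropic class in the second cohomology. We prove that, whenever this class has divisibility greater than one, no base change and birational modification can make the degeneration semistable, or even toroidal, with trivial logarithmic canonical bundle. Such degenerations exist precisely when $n-1$ is not squarefree, starting in dimension ten.

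\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The study of degenerating K3 surfaces rests on a theorem of Kulikov \cite{Kul} and Persson and Pinkham \cite{PP}. It says that, after a finite base change and a birational modification, every projective degeneration becomes semistable with trivial canonical bundle. The resulting models describe the period map at the boundary \cite{FS} and are used to construct modular compactifications \cite{AE}. Hyperk\"ahler manifolds share much of the Hodge theory of K3 surfaces, and it is a basic question whether they share this theorem. The search for such models has been a main motivation for the work on expanded degenerations of Hilbert schemes of points \cite{GHH,Tsc,ST}.

In this paper we answer the question negatively, and we show that the failure can be detected from the monodromy alone.

\subsection{Basic setup}

We work over $\CC$. Let $\Delta$ be a disc with coordinate $t$, which we shrink whenever convenient, and let $\Delta^*=\Delta\setminus\{0\}$. A \emph{degeneration} is a flat projective morphism $\cZ\to\Delta$ whose fibres $Z_t$, for $t\neq0$, are hyperk\"ahler manifolds of dimension $2n$. It is \emph{of $\Kn$ type} if these fibres are deformations of the Hilbert scheme of $n$ points on a K3 surface, with $n\geq 2$.

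\begin{definition}
A \emph{Kulikov model} of $\cZ$ is a proper morphism $f\colon\cX\to\Delta$ from a complex manifold, bimeromorphic to $\cZ$ over $\Delta$, such that the fibres over $\Delta^*$ are hyperk\"ahler manifolds, the special fibre $X_0$ is a reduced simple normal crossing divisor, and $K_{\cX}$ is trivial.
\end{definition}

We do not ask for $\cX$ to be projective or K\"ahler, so algebraic spaces are allowed. We also allow $X_t$ to be a different birational model of $Z_t$.

Let $\Lambda=H^2(Z_t,\ZZ)$ with its Beauville--Bogomolov form, and let $N$ be the logarithm of the unipotent part of the monodromy on $\Lambda_\QQ$. The degeneration is \emph{of type III} if $N^2\neq0$. The image of $N^2$ is then spanned by a primitive isotropic class $\delta\in\Lambda$. The \emph{divisibility} of the degeneration is the positive integer $d$ with
\[
(\delta,\Lambda)=d\,\ZZ .
\]
It depends only on the cusp of the Baily--Borel compactification which the family approaches.

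\subsection{Previous work in this area}

Nagai \cite{Nag} introduced \emph{good degenerations}, which are semistable degenerations carrying a nondegenerate relative logarithmic $2$-form. Their canonical bundle is trivial. He constructed them for Hilbert schemes of two points on type II degenerations of K3 surfaces. Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} proved that a hyperk\"ahler degeneration with finite monodromy has a smooth Kulikov model after base change. As they point out, the same statement is false for Calabi--Yau manifolds. For infinite monodromy they studied the minimal dlt models given by the minimal model program \cite{Fuj}, whose total spaces may be singular.

Explicit models have come from expanded degenerations. Gulbrandsen, Halle and Hulek \cite{GHH} treated Hilbert schemes of points on degenerations without triple points, and Tschanz \cite{Tsc} treated triple points. Shafi and Tschanz \cite{ST} used this to construct good type III degenerations of Hilbert schemes of K3 surfaces. Generalised Kummer varieties are studied by Halle, Hulek and Zhang \cite{HHZ} and by Kennedy-Hunt \cite{KH}. In general the semistable models obtained in this way are Deligne--Mumford stacks, whose coarse spaces have quotient singularities; see \cite[Remark 1.2.4]{ST} and the introduction of \cite{KH}. To our knowledge, no hyperk\"ahler degeneration was known for which singularities or stabilisers are unavoidable.

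\subsection{Main results}

\begin{theorem}\label{main}
Let $\cZ\to\Delta$ be a type III degeneration of $\Kn$ type with divisibility $d>1$. Then no finite base change of $\cZ$ has a Kulikov model.
\end{theorem}

\begin{theorem}\label{examples}
Type III degenerations of $\Kn$ type with divisibility $d$ exist if and only if $d^2$ divides $n-1$. They may be taken to be the moduli spaces $M_h(0,h,2n-2)$ of sheaves on a degenerating family of polarised K3 surfaces $(S_t,h)$ of degree $2n-2$.
\end{theorem}

The Kulikov--Persson--Pinkham theorem therefore fails for $n=5,9,10,13,17,\dots$, and it fails for \emph{every} degeneration approaching the cusps concerned. The first examples are tenfolds, namely compactified Jacobians of the hyperplane sections of K3 surfaces of degree $8$ in $\PP^5$. Allowing toric singularities and multiple components does not help.

\begin{corollary}\label{toroidal}
Let $\cZ$ be as in Theorem \ref{main}. Then no finite base change of $\cZ$ is bimeromorphic to a proper family $\cX\to\Delta$, with hyperk\"ahler fibres over $\Delta^*$, such that $(\cX,X_{0,\mathrm{red}})$ is toroidal and $K_\cX+X_{0,\mathrm{red}}\sim0$.
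\end{corollary}

\subsubsection*{The obstruction.}
We study real tori in the smooth fibres which shrink to a point of the special fibre. The class of the normalised symplectic form restricts to an alternating form on the first homology of such a torus. In a Kulikov model all these forms are pulled back from a single rational form $\varphi$ on $\ZZ^{2n}$. Fix a prime $p$ dividing $d$. An integral class in $H^4$ shows that $\varphi^2/2$ is $p$-integral. On the other hand, two families of stable sheaves give a $2$-torus on which $\varphi$ is not $p$-integral and a $6$-torus on which it is unimodular. No alternating form has these three properties. The families of sheaves are only available for special degenerations, but we show that any Kulikov model deforms to a Kulikov model of a special degeneration.

\subsubsection*{The remaining cases.}
Hilbert schemes of points on type III degenerations of K3 surfaces have $d=1$, so our results do not concern the families of \cite{ST}. We make no claim about degenerations with $d=1$ or about degenerations of type II.

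\subsection{Organisation}

Section \ref{background} recalls the lattice theory and Hodge theory that we need. Section \ref{tori} introduces vanishing tori and describes them in a Kulikov model. In Section \ref{special} we construct two vanishing tori in every special degeneration, and in Section \ref{deform} we reduce to the special case. The main results are proved in Section \ref{proofs}.

\section{Background on lattices and periods}\label{background}

\subsection{The Mukai lattice}\label{mukai}

We write $U$ for the hyperbolic plane and $E_8$ for the negative definite $E_8$ lattice. A birational map between hyperk\"ahler manifolds induces a Hodge isometry on $H^2$, and birational hyperk\"ahler manifolds are deformation equivalent \cite{Huy}.

\subsubsection*{The Torelli theorem.}
Let $X$ be of $\Kn$ type. By \cite[Section 9]{Mar11}, the lattice $\Lambda=H^2(X,\ZZ)$ has a primitive embedding in $\tL=U^4\oplus E_8^2$, canonical up to $O(\tL)$ and compatible with parallel transport. Its orthogonal complement is generated by a vector $v$ with $v^2=2n-2$. Two such manifolds are birational if there is a Hodge isometry between their second cohomology groups which extends to $\tL$ \cite[Corollary 9.9]{Mar11}. The following lemma is also due to Markman \cite{Mar14}.

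\begin{lemma}\label{glue}
Let $\delta\in\Lambda$ be primitive and isotropic of divisibility $d$. Write $\tL=U\oplus\Lambda'$ with $\delta\in U$. Then $v=b\delta+dw$, where $w\in\Lambda'$ is primitive and $b$ is prime to $d$. In particular $n-1=d^2m$ for some integer $m\geq1$.
\end{lemma}

\begin{proof}
Since $(v,\delta)=0$, we have $v=b\delta+d_1w$ with $w\in\Lambda'$ primitive and $d_1>0$. As $v$ is primitive, $b$ is prime to $d_1$. A vector $x$ lies in $v^\perp$ exactly when $b(x,\delta)+d_1(x,w)=0$, and $((x,\delta),(x,w))$ takes every value in $\ZZ^2$ as $x$ ranges over $\tL$. Hence $d_1=d$.
\end{proof}

\subsubsection*{Moduli of sheaves.}
Let $S$ be a projective K3 surface. Let $v_1=(0,c,\chi)$ be a primitive Mukai vector with $c\neq 0$ nef and $\chi\neq0$, and let $H$ be a generic polarisation. The moduli space $M=M_H(v_1)$ of stable sheaves is a K3 surface if $v_1^2=0$, and is projective of $\Kn$ type if $v_1^2=2n-2>0$. The Mukai homomorphism is a Hodge isometry to $H^2(M,\ZZ)$ from $v_1^\perp/\ZZ v_1$ or $v_1^\perp$ respectively. In the second case, $v_1^\perp\subset H^*(S,\ZZ)$ is the embedding above. See \cite{Muk,Yos} and \cite[Theorem 3.6]{BM}.

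Let $\sigma_M$ be the image of a symplectic form $\sigma_S$ under the Mukai homomorphism, and let $\mathcal G$ be a family of sheaves in $M$ over a smooth variety $B$. By the definition of this homomorphism, the pullback of $\sigma_M$ to $B$ is, up to a universal sign, the $2$-form
\begin{equation}\label{mumford}
\ch_2(\mathcal G)^*\sigma_S
\end{equation}
induced by the family of zero-cycles $\ch_2(\mathcal G)$ in the sense of Mumford \cite{Mum}. This form depends additively on the class of $\ch_2(\mathcal G)$ in $\mathrm{CH}_0(S_{\CC(B)})_\QQ$, and constant cycles contribute zero.

\subsection{Limit Hodge structures}\label{limit}

Consider a type III degeneration with unipotent monodromy. There is $\lambda\in\Lambda_\QQ$, with $(\lambda,\delta)=0$ and $\lambda^2>0$, such that
\[
Nx=(x,\delta)\lambda-(x,\lambda)\delta .
\]
The weight filtration on $H^2$ has $W_0=W_1=\QQ\delta$ and $W_2=W_3=\delta^\perp$. We always normalise the symplectic form $\sigma_t$ by
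\[
(\sigma_t,\delta)=1 .
\]
Set $z=\log t/2\pi i$. By the nilpotent orbit theorem, $[\sigma_t]=\exp(zN)\,\omega(t)$ for a holomorphic map
\[
\omega\colon\Delta\longrightarrow Q=\{\omega\in\Lambda_\CC \mid (\omega,\omega)=0,\ (\omega,\delta)=1\}.
\]
Pairing with $\delta^\perp$ identifies $Q$ with the affine space of linear forms on $\delta^\perp_\CC$ taking the value $1$ on $\delta$. For $\Kn$ type it has dimension $21$.

Now let $f\colon\cX\to\Delta$ be a Kulikov model, and write $\Omega^p_{\log}=\Omega^p_{\cX/\Delta}(\log X_0)$. A \emph{stratum} is a connected component of an intersection of components of $X_0$. The strata are Moishezon manifolds. They therefore have Hodge decompositions, which is what Steenbrink's construction of the limit mixed Hodge structure uses; see \cite{Ste} and \cite[Chapter 11]{PS}. We need two of its consequences. First, the sheaves $R^qf_*\Omega^p_{\log}$ are locally free, commute with base change, and are the graded pieces of the Hodge filtration on Deligne's canonical extension. Second, $\Gr^W_{4n}H^{2n}$ is the homology in degree $2n$ of the dual complex of $X_0$.

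\begin{lemma}\label{nondeg}
On a Kulikov model, $\sigma$ extends to a nondegenerate section of $\Omega^2_{\log}$.
\end{lemma}

\begin{proof}
By the above, $\sigma$ generates $f_*\Omega^2_{\log}$. The section $\sigma^n$ of the trivial bundle $\Omega^{2n}_{\log}$ has limit class $\omega(0)^n$. This class is nonzero because $\Sym^nH^2$ injects into $H^{2n}$ \cite{Ver96}. Hence $\sigma^n$ vanishes nowhere on $X_0$.
\end{proof}

\section{Vanishing tori}\label{tori}

In this section we define vanishing tori and show that they can be transported along meromorphic maps. We then prove that a Kulikov model has one vanishing torus through which all the others factor, and we establish an integrality property of this torus.

\subsection{Definition and functoriality}

Let $\cX\to\Delta$ be proper, with hyperk\"ahler fibres over $\Delta^*$, and bimeromorphic to a type III degeneration.

\begin{definition}
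A \emph{vanishing torus} of rank $k$ in $\cX$ is a collection of continuous maps $\tau_t\colon(S^1)^k\to X_t$, for small real $t>0$, which converge uniformly to a point of $X_0$ as $t\to0$. Its \emph{period form} is $\tau_t^*[\sigma_t]\in H^2((S^1)^k,\CC)$, viewed as an alternating form on $\ZZ^k$.
\end{definition}

By a \emph{toric germ} we mean a fibre product, over a disc with coordinate $s$, of finitely many germs at the origin of the form $\{y_0\cdots y_l=s^e\}$. The Milnor fibre of a toric germ of relative dimension $k$ has the homotopy type of $(S^1)^k$.

\begin{lemma}\label{transport}
Let $V$ be a toric germ and let $\rho\colon V\dashrightarrow\cX$ be a meromorphic map such that $t\circ\rho$ is a positive power of $s$. Then, for small $s>0$, the Milnor fibre $V_s$ retracts onto a torus $T_s$ near which $\rho$ is holomorphic, and the maps $\rho|_{T_s}$ form a vanishing torus in $\cX$.
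\end{lemma}

\begin{proof}
By Hironaka's Chow lemma, $\rho$ is holomorphic on the blow-up of an ideal generated by nonzero germs $g_1,\dots,g_r$. Give $s$ weight $1$, and give the coordinates $y_j$ positive real weights $a_j$ compatible with the equations of $V$. For a very general choice, distinct monomial functions on $V$ have distinct weights. Let $T_s\subset V_s$ be the torus on which $|y_j|=s^{a_j}$ for all $j$.

Each $g_i$ has a unique term of least weight, and on $T_s$ it equals this term times $1+o(1)$, uniformly as $s\to0$. So no $g_i$ vanishes on $T_s$, and $(g_1:\dots:g_r)$ converges uniformly to a point of $\PP^{r-1}$. The lifts of the $T_s$ therefore converge to a point of the blow-up, and their images converge to a point of $X_0$.
\end{proof}

\subsection{Vanishing tori in a Kulikov model}

Let $\cX$ be a Kulikov model of a type III degeneration. We call a stratum of dimension zero a \emph{corner}. For a stratum $Y$, let $D_Y$ be the union of the smaller strata contained in $Y$. The iterated residue of $\sigma^n$ is a nowhere vanishing section $\Omega_Y$ of $K_Y+D_Y$. In particular, a stratum of dimension one which contains a corner is a rational curve containing exactly two corners. We say that these two corners are \emph{linked}.

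For projective models the next lemma is contained in work of Koll\'ar \cite[Section 4.4]{Kol} and of Nicaise and Xu \cite{NX}. We give a proof, as our models need not be projective.

\begin{lemma}\label{links}
Every stratum contains a corner, and any two corners are joined by a chain of linked corners.
\end{lemma}

\begin{proof}
We have $N^{2n}\neq0$ on $\Sym^nH^2\subset H^{2n}$. Hence some $2n+1$ components of $X_0$ meet, and there is a corner.

Call a stratum \emph{deep} if it contains a corner. We show by induction on $k=\dim Y$ that all strata inside a deep stratum $Y$ are deep. This is clear for $k\leq1$. For $k\geq2$, let $D'$ be the union of the deep components of $D_Y$. All corners of $Y$ lie on $D'$ and on no other component of $D_Y$. The residues of $\Omega_Y$ at these corners form a nonzero cycle of dimension $k-1$ in the dual complex of $D'$. By Deligne's theory, this cycle is a class in $\Gr^W_{2k}H^k(Y\setminus D')$, which has type $(k,k)$. It therefore comes from a nonzero section of $K_Y+D'$. But $H^0(K_Y+D_Y)$ is spanned by $\Omega_Y$, which has a pole along every component of $D_Y$. So $D'=D_Y$, and the inductive hypothesis gives the claim.

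It follows that any component of $X_0$ which meets a deep component is deep. As $X_0$ is connected, all strata are deep.

Finally, consider the equivalence relation on corners generated by linking. The residues of $\sigma^n$ at the corners in one equivalence class form a nonzero $2n$-cycle of the dual complex of $X_0$. Since $\dim\Gr^W_{4n}H^{2n}\leq h^{2n,0}=1$, there is only one class.
\end{proof}

For $x\in X_0$, let $F_x\subset X_t$ be the Milnor fibre at $x$. We fix a corner $x_0$, so that $F_{x_0}\simeq(S^1)^{2n}$, and set
\[
\varphi=[\sigma_t]|_{F_{x_0}} .
\]
This is an alternating form on $H_1(F_{x_0},\ZZ)\cong\ZZ^{2n}$.

\begin{proposition}\label{onetorus}
The period form of any vanishing torus of rank $k$ in $\cX$ is, for small $t$, the pullback of $\varphi$ along a homomorphism $\ZZ^k\to\ZZ^{2n}$.
\end{proposition}

\begin{proof}
A vanishing torus converging to $x$ lies in $F_x$ for small $t$. So it suffices to show that $F_x\to X_t$ factors through $F_{x_0}$ up to homotopy.

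Recall that the collapsing map $X_t\to X_0$ is an $(S^1)^j$-bundle over each open stratum of codimension $j$ in $X_0$. By Lemma \ref{links}, we can move $x$ within its open stratum into a small neighbourhood of a corner. This moves $F_x$ into the Milnor fibre of that corner.

Now let two corners be linked by a curve $C$. The part of $X_t$ over $C\setminus D_C\cong\CC^*$ is an $(S^1)^{2n-1}$-bundle. Its restriction to a punctured neighbourhood of either corner is homotopy equivalent, by inclusion, both to the whole bundle and to the Milnor fibre of that corner. We conclude by following a chain of linked corners to $x_0$.
\end{proof}

\subsection{An integrality property}

Let $S$ be a K3 surface and $n\geq3$. Write $H^2(S^{[n]},\ZZ)=H^2(S,\ZZ)\oplus\ZZ e$, where $2e$ is the class of the exceptional divisor. In this subsection we write $q(\gamma)=(\gamma,\gamma)$, so that $q(e)=2-2n$, and powers denote cup products. Let $\zeta\in H^4(S^{[n]},\ZZ)$ be the image of the class of a point of $S$ under the correspondence given by the universal subscheme.

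\begin{lemma}\label{intersection}
Let $A=(2n-3)!!$. For $\gamma=\gamma_0+xe$ with $\gamma_0\in H^2(S,\CC)$, we have
\[
\int_{S^{[n]}}\zeta\gamma^{2n-2}=A\,q(\gamma)^{n-2}\bigl(q(\gamma)+(n-1)x^2\bigr).
\]
\end{lemma}

\begin{proof}
If $q(\gamma)=0$ then $\gamma^{n+1}=0$ \cite{Ver96}. So the left hand side and its derivatives of order at most $n-3$ vanish on the quadric $q=0$, and it is divisible by $q^{n-2}$. It is also invariant under the monodromy group of $S$. It therefore equals $q^{n-2}(A'q+Bx^2)$ for some constants $A'$ and $B$.

The classes $\zeta$ and $\gamma_0$ are pulled back from $\Sym^nS$, where we compute
\[
\int\gamma_0^{2n}=(2n-1)!!\,q(\gamma_0)^n,\qquad \int\zeta\gamma_0^{2n-2}=(2n-3)!!\,q(\gamma_0)^{n-1}.
\]
Thus $A'=A$. The symmetric product has a transversal $A_1$ singularity at a general point of the diagonal, so $e^2$ pushes forward to $-\frac12$ times the class of the diagonal. The diagonal is the birational image of $S\times\Sym^{n-2}S$, with the first point counted twice. Applying the two formulae above to $\Sym^{n-2}S$ gives
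\[
\int\zeta e^2\gamma_0^{2n-4}=-\frac12\Bigl(2(2n-5)!!+4\binom{2n-4}{2}(2n-7)!!\Bigr)q(\gamma_0)^{n-2}=-A\,q(\gamma_0)^{n-2}.
\]
Comparing coefficients of $x^2$ yields $-\binom{2n-2}{2}A=B-(n-1)(2n-2)A$. Hence $B=(n-1)A$.
\end{proof}

\begin{proposition}\label{integral}
Let $\cX$ be a Kulikov model of a type III degeneration $\cZ$ of $\Kn$ type, with $n\geq3$ and divisibility $d$. Then $\varphi$ is rational and independent of $t$, and there is an integer $c$ prime to $d$ such that
\[
c^2\varphi^2/2\in H^4(F_{x_0},\ZZ).
\]
\end{proposition}

\begin{proof}
Identify $H^*(Z_t,\ZZ)$ with $H^*(S^{[n]},\ZZ)$ by parallel transport, and write $\delta=\delta_0+ce$. As $H^2(S,\ZZ)$ is unimodular, $d$ divides $\delta_0$. As $\delta$ is primitive, $c$ is prime to $d$.

Choose an isotropic $\alpha\in\Lambda_\QQ$ with $(\alpha,\delta)=1$. Substitute $\gamma=\delta+\varepsilon\alpha$ in Lemma \ref{intersection} and in the Fujiki relation $\int\gamma^{2n}=(2n-1)!!\,q(\gamma)^n$. The coefficients of $\varepsilon^{n-2}$ and of $\varepsilon^n$ respectively give
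\[
\int\zeta\,\delta^n\alpha^{n-2}=n!\,c^2/2,\qquad\int\alpha^2\,\delta^n\alpha^{n-2}=n!\,.
\]
The weight filtration is multiplicative, so the functional $y\mapsto\int y\,\delta^n\alpha^{n-2}$ on $H^4$ vanishes on $W_7$. Moreover $H^4/W_7$ has dimension at most $h^{4,0}=1$. Hence
\begin{equation}\label{weights}
\zeta-c^2\alpha^2/2\in W_7H^4,\qquad [\sigma_t]-\alpha\in W_3H^2_\CC,
\end{equation}
where the second statement holds because $W_3H^2=\delta^\perp$.

After a base change, $\cZ$ has a projective semistable model $\cW$ with the same smooth fibres. We apply Lemma \ref{transport} to the base change of the germ of $\cX$ at $x_0$ and its bimeromorphic map to $\cW$. This gives a vanishing torus $\tau_t$ in $\cW$ with period form $\varphi$. It factors through a Milnor fibre $F$ of $\cW$.

Restriction from the limit mixed Hodge structure to $H^j(F)$ is a morphism of mixed Hodge structures. Since $\cW$ is semistable, $H^j(F)$ is pure of weight $2j$ \cite[Chapters 11 and 12]{PS}. So $\tau_t^*$ kills both classes in \eqref{weights}. Therefore $\varphi=\tau_t^*\alpha$ and $c^2\varphi^2/2=\tau_t^*\zeta$. Being rational and continuous in $t$, the form $\varphi$ is constant.
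\end{proof}

\section{Special degenerations}\label{special}

In this section we single out degenerations whose very general fibres are birational to certain moduli spaces of sheaves, and we construct two vanishing tori in them. Throughout, $\cZ$ is a type III degeneration of $\Kn$ type with unipotent monodromy and divisibility $d>1$. By Lemma \ref{glue} we have $n-1=d^2m$, so $n\geq5$.

\subsection{The lattices}

Let $P$ be the lattice with basis $R_1,\dots,R_5,D$, where
\[
R_i^2=-2,\qquad D^2=-4,\qquad D\cdot R_1=1,
\]
and all other products are zero. Its only vectors of square $-2$ are the $\pm R_i$.

We embed $P$ primitively in $E_8^2$ as follows. We send $R_2,\dots,R_5$ to four orthogonal simple roots of the first factor. In the second factor we take a chain $\alpha_1,\dots,\alpha_4$ of simple roots, and we set $R_1=\alpha_1$ and $D=\alpha_2+\alpha_4$. Let
\[
K=U\oplus P\ \subset\ K_1=U\oplus E_8^2 .
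\]

\begin{definition}
We say that $\cZ$ is \emph{special} if there is an embedding $K_1\subset\Lambda$, orthogonal to $\delta$ and $\lambda$, such that $\Pic(Z_t)=K$ for all but countably many $t$.
\end{definition}

Assume for the rest of this section that $\cZ$ is special. Since $K_1$ is unimodular, $K\oplus\ZZ v$ is primitive in $\tL$. By the four squares theorem, we may write $m=k_1^2+\dots+k_5^2$ with $k_1=1$ and $k_i\geq0$. We set
\[
a_i=dk_i,\qquad u=v-\sum a_iR_i .
\]
The vector $u$ is primitive and isotropic. Let $U^\perp$ be the orthogonal complement in $\tL$ of the summand $U$ of $K$. Both $U^\perp$ and $u^\perp/\ZZ u$ are K3 lattices, and $\sigma_t$ defines a period point in each. We denote the corresponding K3 surfaces by $S_t$ and $S'_t$, and their symplectic forms with class $\sigma_t$ by $\sigma_S$ and $\sigma_{S'}$.

\begin{lemma}\label{divisible}
The class $\delta$ is primitive in $U^\perp$ and is divisible by $d$ in $u^\perp/\ZZ u$.
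\end{lemma}

\begin{proof}
The first claim holds because $\delta$ is primitive in $\tL$. By Lemma \ref{glue}, $b\delta=u+dy$ with $y=\sum k_iR_i-w$. As $\delta$ and $u$ lie in $u^\perp$, so does $y$. The second claim follows because $b$ is prime to $d$.
\end{proof}

\subsection{Two families of stable sheaves}

The second map below is a Brill--Noether construction of the kind studied in \cite{Mar01}.

\begin{proposition}\label{twomaps}
Suppose that $\Pic(Z_t)=K$. Then there are rational maps $\rho\colon S_t^3\dashrightarrow Z_t$ and $\rho'\colon S'_t\dashrightarrow Z_t$ such that
\[
\rho^*\sigma_t=\pm(p_1^*\sigma_S+p_2^*\sigma_S+p_3^*\sigma_S),\qquad\rho'^*\sigma_t=\pm\sigma_{S'},
\]
where the $p_i$ are the projections.
\end{proposition}

\begin{proof}
Write $S=S_t$. Its Picard lattice is $\ZZ v\oplus P$. We write $h$ and $E=h-\sum a_iR_i$ for $v$ and $u$ viewed as divisor classes on $S$.

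\medskip
\emph{The curves on $S$.} After changing the marking by reflections and a sign, we may assume that $h$ is nef and that the $R_i$ are effective. They are the only effective $(-2)$-classes orthogonal to $h$, so they are disjoint smooth rational curves. No class has degree $1$ against $h$. Hence $|h|\cong\PP^n$ is base point free, and its general member is smooth of genus $n$.

We check that $E$ is nef. We have $E\cdot R_i=2a_i\geq0$. Any other $(-2)$-curve has class $xh-y$, with $x\geq1$, $y\in P$ and $-y^2=x^2h^2+2$. The Cauchy--Schwarz inequality in $P$ gives
\[
E\cdot(xh-y)\ \geq\ xh^2-\sqrt{h^2(x^2h^2+2)}\ >\ -1 .
\]
So $E$ is nef, and $|E|$ is a pencil of curves of genus one.

\medskip
\emph{The moduli spaces.} Let $v_1=(0,h,2n-2)$ and $u_1=(0,E,2n-2)$. Choose a polarisation $H$, generic for both vectors, and so close to the ray of $h$ that
\begin{equation}\label{polarisation}
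\frac{1}{H\cdot R_i}>\frac{2n-2}{H\cdot h}\qquad\text{for all } i.
\end{equation}
We identify $H^*(S,\ZZ)$ with $\tL=U\oplus U^\perp$. Since $h^2=h\cdot E=2n-2$, twisting by $\cO(h)$ takes $v$ to $v_1$ and $u$ to $u_1$, and it fixes $\sigma_S$. By Section \ref{mukai}, $Z_t$ is birational to $M=M_H(v_1)$, and $S'_t$ is isomorphic to $M'=M_H(u_1)$.

The transcendental lattices of $Z_t$ and $S'_t$ have odd rank $15$, so their only Hodge isometries are $\pm1$. The forms $\sigma_t$ and $\sigma_{S'}$ therefore correspond to $\pm\sigma_M$ and $\pm\sigma_{M'}$. It suffices to construct the two maps with target $M$ and to check that they induce maps to $Z_t$; we deal with this last point at the end of the proof.

\medskip
\emph{The first map.} General points $x_1,\dots,x_n\in S$ lie on a unique curve $C\in|h|$, which is smooth. The sheaf
\[
\cO_C\bigl(x_1+\dots+x_{n-1}+(2n-2)x_n\bigr)
\]
is stable with Mukai vector $v_1$. Fixing general $x_4,\dots,x_n$, we obtain a rational map $S^3\dashrightarrow M$. The class $\ch_2$ of this sheaf is $x_1+x_2+x_3$ plus a constant cycle. By \eqref{mumford}, the pullback of $\sigma_M$ is as required.

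\medskip
\emph{Stable extensions.} A general point of $M'$ is a line bundle $L$ on a smooth member of $|E|$. The space
\[
W_i=\Ext^1(L,\cO_{R_i}(-1))
\]
has dimension $E\cdot R_i=2a_i$. A choice of subspaces $V_i\subset W_i$ of dimension $a_i$ defines an extension
\[
0\longrightarrow G_0=\bigoplus_i\cO_{R_i}(-1)\otimes V_i^\vee\longrightarrow G\longrightarrow L\longrightarrow0 .
\]
The sheaf $G$ is pure with Mukai vector $v_1$, and its slope is $(2n-2)/(H\cdot h)>0$. We have $\Hom(G,\cO_{R_i}(-1))=0$, because the connecting homomorphism is the inclusion $V_i\to W_i$.

We claim that $G$ is stable. Let $0\to G'\to G\to G''\to0$ be exact, with $G'$ and $G''$ pure and nonzero. The support of $L$ has multiplicity one in $G$, so one of $G'$ and $G''$ is supported on $\bigcup R_i$.

If it is $G'$, then $G'\subset G_0$. So $H^0(G')=0$, and the slope of $G'$ is at most zero. If it is $G''$, take a stable quotient of $G''$ of minimal slope. A stable sheaf has Mukai vector of square at least $-2$, so this quotient is some $\cO_{R_i}(j)$. By the vanishing above, $j\geq0$. The slope of $G''$ is then at least $1/(H\cdot R_i)$, which exceeds that of $G$ by \eqref{polarisation}. This proves the claim.

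\medskip
\emph{The second map.} We must choose the $V_i$ over the function field $\CC(M')$ itself, since passing to a cover would multiply the periods. Over this field the universal sheaf $L$ is twisted by a Brauer class $\beta$, and the $W_i$ are twisted vector spaces. Twisted vector spaces are modules over a division algebra. Their dimensions are thus multiples of the index of $\beta$, and every smaller multiple is the dimension of a twisted subspace.

Applying this to the cohomology of $L$ and of $L(D)$, we see that the index divides
\[
\chi(L)-\chi(L(D))=-E\cdot D=d .
\]
As $d$ divides $a_i$, there are twisted subspaces $V_i\subset W_i$ of dimension $a_i$. The corresponding twisted sheaf $G$ is geometrically stable, so it defines a rational map $M'\dashrightarrow M$. Over a finite extension which splits $\beta$, the classes $\ch_2(G)$ and $\ch_2(L)$ differ by a constant cycle. By \eqref{mumford}, the pullback of $\sigma_M$ is $\sigma_{M'}$.

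\medskip
\emph{Passing from $M$ to $Z_t$.} Resolve $M\dashrightarrow Z_t$ by a sequence of blow-ups $\widetilde M\to M$ with smooth centres. The fibres of each blow-up are points or projective spaces over the residue field. So every point of $M$ with values in a field lifts to $\widetilde M$, and both rational maps lift. The pullbacks of $\sigma_M$ and $\pm\sigma_t$ to $\widetilde M$ agree. Composing the lifts with $\widetilde M\to Z_t$ gives $\rho$ and $\rho'$.
\end{proof}

\subsection{Two vanishing tori}

\begin{lemma}\label{spread}
Let $\cY\to\Delta$ be projective, and smooth with connected fibres over $\Delta^*$. Let $\eta$ be a relative holomorphic $2$-form on $\cY$ over $\Delta^*$. Suppose that for all but countably many $t$ there is a rational map $Y_t\dashrightarrow Z_t$ which pulls $\sigma_t$ back to $\pm\eta_t$. Then, after a finite base change, there is a meromorphic map $\cY\dashrightarrow\cZ$ over $\Delta$ which pulls $\sigma$ back to $\pm\eta$.
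\end{lemma}

\begin{proof}
The relative Hilbert scheme of $\cY\times_\Delta\cZ$ has countably many components, each projective over $\Delta$. The graphs of rational maps between smooth fibres form a Zariski open subset $\mathcal H$ of it. The map on $H^2$ induced by a graph is locally constant on $\mathcal H$. So, for each sign, the condition on the forms is locally the vanishing of holomorphic functions of $t$.

Since the condition is met for uncountably many $t$, it holds on a nonempty open subset of some irreducible component of $\mathcal H$ which dominates $\Delta$. It then holds on the whole component. We take a germ of a curve in the closure of this component, centred over $t=0$ and otherwise contained in $\mathcal H$.
\end{proof}

\begin{proposition}\label{twotori}
A Kulikov model $\cX$ of the special degeneration $\cZ$ contains:
\begin{enumerate}
\item[(a)] a vanishing torus of rank $6$ whose period form is integral and unimodular;
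\item[(b)] a vanishing torus of rank $2$ whose period form is $\pm1/d'$ times the generator of $H^2((S^1)^2,\ZZ)$, where $d'$ is a multiple of $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
After a base change the monodromy acts on $\tL$, fixing $K\oplus\ZZ v$. The periods of $S_t$ and $S'_t$ then form polarisable variations of Hodge structure of type III, with $W_0=\QQ\delta$ in both cases. We apply the surjectivity of the period map, Borel's extension theorem and the Kulikov--Persson--Pinkham theorem. After a further base change, they give Kulikov models $\cS$ and $\cS'$ of projective degenerations with these periods.

In a type III Kulikov model of K3 surfaces, the class of the Milnor fibre at a triple point is a primitive generator of $W_0$; see \cite[Section 1]{FS} and \cite[Section 3]{AE}. By Lemma \ref{divisible}, this class is $\pm\delta$ for $\cS$, and it is $\pm\delta/d'$ for $\cS'$, where $d$ divides $d'$. The integrals of $\sigma_S$ and $\sigma_{S'}$ over these tori are therefore $\pm1$ and $\pm1/d'$.

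We now apply Proposition \ref{twomaps} and Lemma \ref{spread} to projective models of $\cS\times_\Delta\cS\times_\Delta\cS$ and $\cS'$. After another base change, we obtain meromorphic maps from these two families to $\cX$, which are compatible with the symplectic forms up to sign. The germs at a product of three triple points and at a triple point respectively are toric germs. Lemma \ref{transport} gives (a) and (b).
\end{proof}

\section{Deformations of Kulikov models}\label{deform}

In this section we show that a Kulikov model can be deformed to one with any nearby period, and that among these periods are those of special degenerations. We fix a Kulikov model $f\colon\cX\to\Delta$ of a type III degeneration of $\Kn$ type.

\subsection{Varying the period}

The following result is in the spirit of \cite{FS} and of the logarithmic deformation theory of Kawamata and Namikawa \cite{KN}. We give a direct proof which does not require $X_0$ to be K\"ahler.

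\begin{proposition}\label{vary}
After shrinking $\Delta$, there is $t_1\in\Delta^*$ with the following property. For every $\omega\in Q$ close enough to $\omega(t_1)$, there is a proper semistable family $\cX^\omega\to\Delta$, with trivial canonical bundle and the same monodromy as $\cX$, such that:
\begin{enumerate}
\item[(a)] the smooth fibres carry symplectic forms with class $\exp(zN)\,\omega$;
\item[(b)] the fibres near $t_1$ are hyperk\"ahler manifolds of $\Kn$ type;
\item[(c)] every class in $\Lambda\cap\ker N$ which is orthogonal to $\omega$ has a positive multiple coming from a line bundle on $\cX^\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A formal deformation.} Let $\Theta$ be the sheaf of vector fields on $\cX$ which annihilate $t$. It is dual to $\Omega^1_{\log}$, and so it is isomorphic to $\Omega^1_{\log}$ by Lemma \ref{nondeg}. The sheaves $R^qf_*\Theta$ are therefore locally free and commute with base change.

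The sheaf $\Theta$ governs the deformations of $f$ over $\Delta\times\Spec A$ which are locally trivial on $\cX$, for $A$ an Artin local $\CC$-algebra. The obstruction to lifting such a deformation along a small extension is a section of $R^2f_*\Theta$. Its value at $t\neq0$ is an obstruction to deforming $X_t$, and this vanishes by Bogomolov's theorem. So all obstructions vanish.

Choose a frame $\kappa_1,\dots,\kappa_{21}$ of $R^1f_*\Theta$. The corresponding first order deformation, with parameters $s=(s_1,\dots,s_{21})$, extends to all orders in $s$.

\medskip
\emph{A convergent deformation.} Let $\Def$ be the Kuranishi space of $X_0$, and let $\Def^{\mathrm{lt}}\subset\Def$ be the closed subspace of locally trivial deformations \cite{FK}. Our family over $\Delta\times\Spec\CC[s]/(s)^2$ is induced by a holomorphic map $g_1$ to $\Def$. By formal versality, our formal family over $\CC[[t,s]]$ is induced by a formal map $g$ to $\Def$ such that
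\[
g\equiv g_1\pmod{(s)^2},\qquad g|_{t=0}\text{ factors through }\Def^{\mathrm{lt}} .
\]
These conditions form a system of analytic equations. By Artin's approximation theorem \cite{Art}, they also have a convergent solution. Let $\fX\to\Delta\times B$ be the resulting family, where $B$ is a polydisc. It agrees with the chosen deformation of $\cX$ modulo $(s)^2$.

The family $\fX$ is locally trivial over $t=0$. Near a singular point of $X_0$ it therefore has an equation $x_0\cdots x_k=t\,\psi(x,t,s)$. As $\cX$ is smooth, $\psi$ is a unit, which we absorb into $x_0$. So the restriction of $\fX$ to the graph of any holomorphic map $\Delta\to B$ is semistable.

\medskip
\emph{The periods.} The fibres of $\fX$ near $\Delta^*\times\{0\}$ are hyperk\"ahler. The functions $h^0(\Omega^2_{\log})$ and $h^2(\cO)$ on $\Delta\times B$ equal $1$ on this open set and at the origin. By semicontinuity they equal $1$ on a neighbourhood of the origin. Hence $\sigma$ extends to a nondegenerate relative logarithmic $2$-form on $\fX$. It is closed and its class is isotropic, since this holds on an open set of fibres.

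Set $\omega(t,s)=\exp(-zN)[\sigma_{t,s}]$. This is holomorphic on $\Delta^*\times B$. For each fixed $s$ it extends over $t=0$, because logarithmic de Rham cohomology is the canonical extension; this comparison needs no K\"ahler hypothesis. So $\omega(t,s)$ is holomorphic on $\Delta\times B$. We rescale $\sigma$ so that it takes values in $Q$.

By Griffiths' formula, the derivative of the period along $s_i$ at $s=0$ is the contraction of $\sigma$ with $\kappa_i$. These contractions form a frame of $R^1f_*\Omega^1_{\log}$, also at $t=0$. As $\dim Q=21$, the map $(t,s)\mapsto(t,\omega(t,s))$ is a local isomorphism at the origin.

After shrinking $\Delta$, its inverse is defined on $\Delta\times O$ for a neighbourhood $O$ of $\omega(0)$. For $\omega\in O$, let $\cX^\omega$ be the pullback of $\fX$ to $\Delta\times\{\omega\}$. It satisfies (a), and $\sigma^n$ trivialises its canonical bundle. Choose $t_1\neq0$ with $\omega(t_1)\in O$. If $\omega$ is close to $\omega(t_1)$, then $X^\omega_{t_1}$ is a small deformation of $X_{t_1}$. This gives (b).

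\medskip
\emph{Line bundles.} We apply the local invariant cycle theorem to a smooth modification of $\cX$ which is projective over $\Delta$, and push forward to $\cX$. This shows that every class in $\ker N\subset\Lambda_\QQ$ comes from $H^2(X_0,\QQ)$. We may assume that $\fX$ was taken small enough for these classes to extend to it. A class as in (c) therefore has a multiple coming from $H^2(\cX^\omega,\ZZ)$.

Its image in $H^2(\cX^\omega,\cO)$ is a section of the line bundle on $\Delta$ with fibres $H^2(X^\omega_t,\cO)$. By (a) and (b) this section vanishes near $t_1$, so it is zero. The exponential sequence gives (c).
\end{proof}

\subsection{Density of special periods}

Let $L$ be the lattice $\{x\in\Lambda\mid(x,\delta)=(x,\lambda)=0\}/\ZZ\delta$. In the notation of Lemma \ref{glue}, it is the orthogonal complement in $\Lambda'\cong U^3\oplus E_8^2$ of $w$ and of the projection of $\lambda$. These two vectors span a positive definite plane, so $L$ has signature $(1,19)$.

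An even lattice of rank two embeds primitively in $U^2$, and its primitive embedding in $\Lambda'$ is unique up to isometry \cite[Theorem 1.14.4]{Nik}. Hence $L$ contains a copy of $K_1=U\oplus E_8^2$. We fix one, and with it a primitive embedding $K\subset L$.

For a character $\chi\in\Hom(L,\CC^*)$, we view $\log|\chi|$ as a vector in $L_\RR$. The use of Ratner's theorem in the next proof follows an idea of Verbitsky \cite{Ver15}.

\begin{lemma}\label{dense}
Every character $\chi$ with $(\log|\chi|)^2\leq0$ is a limit of characters $\chi_j$ such that $\chi_j$ is trivial on $g_jK$ for some $g_j\in O(L)$.
\end{lemma}

\begin{proof}
Let $y=\log|\chi|$. By approximation, we may assume that $y^2<0$ and that $(y,x)\neq0$ for all nonzero $x\in L$. The space $K^\perp_\RR\subset L_\RR$ is negative definite of dimension $12$. Choose $y_1$ in it, not proportional to a rational vector, with $y_1^2=y^2$.

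The stabiliser $\mathrm{SO}^+(1,18)$ of $y_1$ is generated by unipotent elements, and it is a maximal connected subgroup of $\mathrm{SO}^+(1,19)$. By Ratner's orbit closure theorem \cite{Rat}, there are two possibilities. Either $O(L)y_1$ is dense among the vectors of square $y^2$, or $O(L)$ meets the stabiliser in a lattice. In the second case the Borel density theorem would make the line $\RR y_1$ rational. So there are $g_j\in O(L)$ with $g_jy_1\to y$.

A nonzero $x\in L$ lies in only finitely many of the $g_jK$, as otherwise $(y,x)=0$. Comparing Fourier coefficients, we see that the Haar measures of the subgroups $\Hom(L/g_jK,S^1)$ converge weakly to that of $\Hom(L,S^1)$. So there are $\theta_j\in\Hom(L/g_jK,S^1)$ converging to $\chi/|\chi|$. We take $\chi_j(x)=\theta_j(x)\exp((g_jy_1,x))$.
\end{proof}

\begin{proposition}\label{reduce}
If a type III degeneration of $\Kn$ type and divisibility $d>1$ has a Kulikov model, then so does some special degeneration with the same $n$ and $d$.
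\end{proposition}

\begin{proof}
Each $\omega\in Q$ defines a character $\chi_\omega(x)=\exp(2\pi i(\omega,x))$ of $L$, and the map $\omega\mapsto\chi_\omega$ is open. Let $t_1$ be as in Proposition \ref{vary}. A polarisation of the degeneration lies in $\ker N$ and is orthogonal to $\omega(t_1)$. So $\log|\chi_{\omega(t_1)}|$ is orthogonal to a positive vector of $L$, and its square is at most zero.

By Lemma \ref{dense}, there are $\omega$ arbitrarily close to $\omega(t_1)$ and $g\in O(L)$ such that $\chi_\omega$ is trivial on $gK$. Since $(\omega,\delta)=1$, the lattice $gK$ has a unique lift to $\Lambda$ which is orthogonal to $\omega$. We extend this to a lift of $gK_1$. In this way we obtain embeddings $K\subset K_1\subset\Lambda$, orthogonal to $\delta$ and $\lambda$, with $\omega\in Q\cap K^\perp$.

We now move $\omega$ to a nearby very general point of $Q\cap K^\perp$. This irreducible variety spans $K^\perp_\CC$ and is preserved by $\exp(zN)$. Hence $X^\omega_{t_1}$ has Picard lattice $K$. As $K$ contains a positive vector, $X^\omega_{t_1}$ is projective \cite{Huy}.

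By Proposition \ref{vary}(c), there is a line bundle on $\cX^\omega$ which is ample on $X^\omega_{t_1}$. Sections of a high power of it define a meromorphic map to some $\PP^r\times\Delta$. This map is an embedding near $X^\omega_{t_1}$, and hence over the complement of a discrete subset of $\Delta$. The fibres over this complement are projective and of $\Kn$ type.

After shrinking $\Delta$, the closure of the image is therefore a degeneration with Kulikov model $\cX^\omega$. A class which is algebraic on uncountably many fibres is also algebraic at $t_1$, by (a). So all but countably many fibres have Picard lattice $K$, and the degeneration is special.
\end{proof}

\section{Non-existence of Kulikov models}\label{proofs}

\subsection{The obstruction}

\begin{proof}[Proof of Theorem \ref{main}]
Base change preserves the type and the divisibility. By Proposition \ref{reduce}, it is enough to rule out a Kulikov model $\cX$ of a special degeneration with $d>1$.

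Let $\varphi$ be the rational alternating form on $\ZZ^{2n}$ attached to a corner of $\cX$, and let $p$ be a prime dividing $d$. In a suitable basis over $\ZZ_p$ we have
\[
\varphi=\sum_{i=1}^np^{\nu_i}\,e_i\wedge f_i,\qquad\nu_1\leq\nu_2\leq\dots\leq\nu_n\leq\infty .
\]
The least valuation of a coefficient of $\varphi^j/j!$ is then $\nu_1+\dots+\nu_j$. Proposition \ref{integral} shows that $\varphi^2/2$ is $p$-integral, so
\[
\nu_1+\nu_2\geq0 .
\]

By Proposition \ref{onetorus}, both period forms of Proposition \ref{twotori} are pullbacks of $\varphi$. The form of rank $2$ is not $p$-integral, so $\nu_1<0$. It follows that $\nu_3\geq\nu_2>0$, and therefore $\nu_1+\nu_2+\nu_3>0$. Thus $\varphi^3/3!$ is divisible by $p$. But its pullback to the torus of rank $6$ generates $H^6((S^1)^6,\ZZ)$, because that period form is unimodular. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toroidal}]
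Suppose that such a family $\cX$ exists. By \cite{KKMS}, it becomes semistable after a finite base change, normalisation and toroidal modifications. These operations are logarithmically \'etale, so they preserve the condition $K_\cX+X_{0,\mathrm{red}}\sim0$. The new special fibre is reduced and hence a principal divisor. The result is a Kulikov model, which contradicts Theorem \ref{main}.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem \ref{examples}]
The condition $d^2\mid n-1$ is necessary by Lemma \ref{glue}. Conversely, let $n-1=d^2m$. In the K3 lattice $U^3\oplus E_8^2$, take a primitive isotropic vector $\delta$ in the first copy of $U$, and a primitive vector $w$ of square $2m$ in the second. Set
\[
h=\delta+dw .
\]
This vector is primitive of square $2n-2$. The computation in Lemma \ref{glue} shows that $\delta$ has divisibility $d$ in $h^\perp$.

The vector $\delta$ defines a zero-dimensional cusp of the Baily--Borel compactification of the moduli space of polarised K3 surfaces of degree $2n-2$. Choose an irreducible curve through this cusp and through a point of Picard rank one. After a base change it carries a projective family $(S_t,h)$, which has type III at the cusp with $W_0=\QQ\delta$.

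The spaces $M_h(0,h,2n-2)$ for the surfaces $S_t$ form a projective family, which we extend over $t=0$ by taking its closure in the relative moduli space of semistable sheaves. The locus of $t$ for which there is a strictly semistable sheaf is Zariski closed. It misses the points of Picard rank one, where all curves in $|h|$ are integral. So for small $t\neq0$ the fibres are smooth of $\Kn$ type.

Twisting by $\cO(-h)$ identifies their second cohomology with $(0,h,0)^\perp=U\oplus h^\perp$, compatibly with the monodromy. This degeneration is therefore of type III, with divisibility $d$.
\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[AE23]{AE} V. Alexeev and P. Engel. Compact moduli of K3 surfaces. \emph{Ann. of Math.} 198 (2023).

\bibitem[Art68]{Art} M. Artin. On the solutions of analytic equations. \emph{Invent. Math.} 5 (1968).

\bibitem[BM14]{BM} A. Bayer and E. Macr\`i. MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations. \emph{Invent. Math.} 198 (2014).

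\bibitem[FK87]{FK} H. Flenner and S. Kosarew. On locally trivial deformations. \emph{Publ. Res. Inst. Math. Sci.} 23 (1987).

\bibitem[FS86]{FS} R. Friedman and F. Scattone. Type III degenerations of K3 surfaces. \emph{Invent. Math.} 83 (1986).

\bibitem[Fuj11]{Fuj} O. Fujino. Semi-stable minimal model program for varieties with trivial canonical divisor. \emph{Proc. Japan Acad. Ser. A} 87 (2011).

\bibitem[GHH19]{GHH} M. G. Gulbrandsen, L. H. Halle and K. Hulek. A GIT construction of degenerations of Hilbert schemes of points. \emph{Doc. Math.} 24 (2019).

\bibitem[HHZ26]{HHZ} L. H. Halle, K. Hulek and Z. Zhang. Degenerations of generalized Kummer varieties. arXiv:2604.14890.

\bibitem[Huy99]{Huy} D. Huybrechts. Compact hyperk\"ahler manifolds: basic results. \emph{Invent. Math.} 135 (1999). Erratum, 152 (2003).

\bibitem[KN94]{KN} Y. Kawamata and Y. Namikawa. Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties. \emph{Invent. Math.} 118 (1994).

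\bibitem[KKMS73]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat. \emph{Toroidal embeddings I}. Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KH26]{KH} P. Kennedy-Hunt. The logarithmic generalised Kummer locus and its tropicalisation. arXiv:2610.08935.

\bibitem[Kol13]{Kol} J. Koll\'ar. \emph{Singularities of the minimal model program}. Cambridge University Press, 2013.

\bibitem[KLSV18]{KLSV} J. Koll\'ar, R. Laza, G. Sacc\`a and C. Voisin. Remarks on degenerations of hyper-K\"ahler manifolds. \emph{Ann. Inst. Fourier} 68 (2018).

\bibitem[Kul77]{Kul} V. S. Kulikov. Degenerations of K3 surfaces and Enriques surfaces. \emph{Math. USSR Izv.} 11 (1977).

\bibitem[Mar01]{Mar01} E. Markman. Brill--Noether duality for moduli spaces of sheaves on K3 surfaces. \emph{J. Algebraic Geom.} 10 (2001).

\bibitem[Mar11]{Mar11} E. Markman. A survey of Torelli and monodromy results for holomorphic-symplectic varieties. In \emph{Complex and differential geometry}, Springer, 2011.

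\bibitem[Mar14]{Mar14} E. Markman. Lagrangian fibrations of holomorphic-symplectic varieties of $\Kn$-type. In \emph{Algebraic and complex geometry}, Springer, 2014.

\bibitem[Muk87]{Muk} S. Mukai. On the moduli space of bundles on K3 surfaces I. In \emph{Vector bundles on algebraic varieties}, Tata Institute, 1987.

\bibitem[Mum69]{Mum} D. Mumford. Rational equivalence of $0$-cycles on surfaces. \emph{J. Math. Kyoto Univ.} 9 (1969).

\bibitem[Nag08]{Nag} Y. Nagai. On monodromies of a degeneration of irreducible symplectic K\"ahler manifolds. \emph{Math. Z.} 258 (2008).

\bibitem[NX16]{NX} J. Nicaise and C. Xu. The essential skeleton of a degeneration of algebraic varieties. \emph{Amer. J. Math.} 138 (2016).

\bibitem[Nik80]{Nik} V. V. Nikulin. Integral symmetric bilinear forms and some of their applications. \emph{Math. USSR Izv.} 14 (1980).

\bibitem[PP81]{PP} U. Persson and H. Pinkham. Degeneration of surfaces with trivial canonical bundle. \emph{Ann. of Math.} 113 (1981).

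\bibitem[PS08]{PS} C. Peters and J. Steenbrink. \emph{Mixed Hodge structures}. Springer, 2008.

\bibitem[Rat91]{Rat} M. Ratner. Raghunathan's topological conjecture and distributions of unipotent flows. \emph{Duke Math. J.} 63 (1991).

\bibitem[ST25]{ST} Q. Shafi and C. Tschanz. From logarithmic Hilbert schemes to degenerations of hyperk\"ahler varieties. arXiv:2512.21190.

\bibitem[Ste76]{Ste} J. Steenbrink. Limits of Hodge structures. \emph{Invent. Math.} 31 (1976).

\bibitem[Tsc23]{Tsc} C. Tschanz. Expansions for Hilbert schemes of points on semistable degenerations. arXiv preprint, 2023.

\bibitem[Ver96]{Ver96} M. Verbitsky. Cohomology of compact hyperk\"ahler manifolds and its applications. \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem[Ver15]{Ver15} M. Verbitsky. Ergodic complex structures on hyperk\"ahler manifolds. \emph{Acta Math.} 215 (2015).

\bibitem[Yos01]{Yos} K. Yoshioka. Moduli spaces of stable sheaves on abelian surfaces. \emph{Math. Ann.} 321 (2001).

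\end{thebibliography}

\end{document}
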